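\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,geometry,float,amsmath,amssymb,amsthm}
\usepackage[authoryear,round]{natbib}
\usepackage{hyperref}
\floatstyle{ruled}
\newfloat{algorithm}{tbp}{loa}
\floatname{algorithm}{Algorithm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Sb}{\mathbf{S}}
\newcommand{\Xb}{\mathbf{X}}
\newcommand{\Yb}{\mathbf{Y}}
\newcommand{\Cb}{\mathbf{C}}
\newcommand{\Rb}{\mathbf{R}}
\newcommand{\Ob}{\mathbf{O}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\eps}{\epsilon}
\allowdisplaybreaks

\begin{document}
\title{Exponential Space Is Necessary and Sufficient for\\ Optimal Streaming $k$-Submodular Maximization}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Known single-pass algorithms with near-linear space reach an approximation ratio of about $0.3178$ for monotone $k$-submodular maximization with a budget for each part, and for submodular maximization with a matroid constraint. For matroids, the ratio $1/2$ is attainable with space exponential in the rank, and known lower bounds do not exclude it with polynomial space. We show that the price of closing this gap is exponential in the number of parts $k$. A ratio of $0.332$ requires space $2^{k^{\Omega(1)}}$, and a ratio of $0.486$ requires space $2^{\Omega(k)}$. Both bounds hold for coverage functions under a partition matroid, for small and large budgets, and against unbounded computation. In particular, space polynomial in the rank is not enough for a ratio of $1/3$. Conversely, we give a deterministic single-pass algorithm for monotone $k$-submodular maximization with arbitrary budgets that achieves the optimal ratio $1/2-\eps$. It stores $r\log r\cdot2^{\mathrm{poly}(k/\eps)}$ items, where $r\ge2$ is the total budget.
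\end{abstract}

\section{Introduction}

We study the memory needed to maximize a monotone $k$-submodular function in one pass. Items from a ground set $V$ arrive in adversarial order. The goal is to output disjoint sets $S_1,\dots,S_k$ with $|S_a|\le n_a$ and large value $f(S_1,\dots,S_k)$. The problem models the allocation of ads to advertisers with contracts \citep{feldman09}, as well as influence maximization and sensor placement with several types \citep{ohsaka15}. It contains submodular maximization under a partition matroid with $k$ parts.

Let $r=\sum_a n_a$. \citet{spaeh23} gave an algorithm that stores $O(r)$ items and whose ratio tends to $0.3178$ as the budgets grow. They left open the gap to the offline setting, where greedy achieves $1/3$ \citep{ohsaka15}. The same constant $0.3178$ is the best known for matroids with near-linear space \citep{feldman22}, and \citet{hajiaghayi26} recently showed that it is almost optimal in that regime.

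Much less is known about larger space. \citet{huang22} obtain a ratio of $1/2$ for matroids with space exponential in the rank. Going beyond $1/2$ requires space proportional to the length of the stream, up to factors polynomial in the rank \citep{huang22,feldman23}. To our knowledge, no result has ruled out a ratio of $1/2$ with space $r^{2}$ or $r^{100}$. Near-linear lower bounds need not persist at such sizes. For maximum matching, the optimal ratio is $1/2$ with near-linear space \citep{assadi26}, while quadratic space gives an exact solution. We ask whether polynomial space has a similar effect on submodular maximization, and if not, how much space is needed.

\subsection{Our Contributions and Techniques}

\begin{table}[t]
\caption{\label{tb:results}Single-pass results for monotone objectives. Here $k$ is the number of parts, $r$ is the total budget or rank, and $m=|V|$. Lower bounds for partition matroids also apply to $k$-submodular maximization.}
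\medskip\centering\scriptsize
\begin{tabular}{|c|c|c|c|c|}
\hline
\textbf{Type}&\textbf{Reference}&\textbf{Problem}&\textbf{Approx.}&\textbf{Space}\\
\hline
algorithm&\citep{spaeh23}&$k$-submodular&$0.3178$ for large budgets&$O(r)$\\
&\citep{feldman22}&matroid&$0.3178$&$\widetilde O(r)$\\
&\citep{huang22}&matroid&$\frac12-\eps$&exponential in $r$\\
&\textbf{Theorem \ref{thm:alg}}&$k$-submodular&$\frac12-\eps$&$\widetilde O(r)\cdot2^{\mathrm{poly}(k/\eps)}$\\
\hline
lower bound&\citep{feldman23}&cardinality&$\frac12+\eps$&$\Omega(m/\mathrm{poly}(r))$\\
&\citep{hajiaghayi26}&matroid&above $0.31857$&more than $r\,\mathrm{polylog}(m)$\\
&\textbf{Theorem \ref{thm:subexp}}&partition matroid&$0.332$&$2^{k^{\Omega(1)}}$\\
&\textbf{Theorem \ref{thm:exp}}&partition matroid&$0.486$&$2^{\Omega(k)}$\\
\hline
\end{tabular}
\end{table}

Our main result is that a ratio of $0.332$ requires space $2^{k^{\Omega(1)}}$ (Table \ref{tb:results}). For matroids and space polynomial in the rank, this narrows the range of the optimal ratio from $[0.3178,0.5]$ to $[0.3178,0.332]$. It also shows that the offline greedy ratio of $1/3$ is out of reach for such algorithms. In the hard instance, each part stops receiving items at a random time. The parts that stop together form a cluster in a high-dimensional grid. Almost every item of such a part covers only weight inside the cluster, where it is redundant. The valuable items are those aimed at the boundary of the cluster. The boundary has $k^{\Omega(1)}$ bits of entropy at every single part, and it is determined only after these items have passed.

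For ratios close to $1/2$, a second construction raises the bound to $2^{\Omega(k)}$. With unit budgets, this is tight up to a factor $\log k$ in the exponent. Thus the exponential dependence on the rank in the algorithm of \citet{huang22} is necessary.

We then show that an exponential dependence on $k$ is also sufficient, whatever the budgets are. Our algorithm runs a price-based greedy rule under every short schedule of prices. The main step is to prove that some schedule with $\mathrm{poly}(k/\eps)$ price changes is good, even though the changes can only be triggered by events that the algorithm observes. For fixed $k$ and $\eps$, this gives the optimal single-pass ratio with near-linear space and time.

\subsection{Additional Related Work}

\paragraph{Matroid constraints}
\citet{chakrabarti15} gave a single-pass $1/4$ approximation. The constant $0.3178$ first appeared in the work of \citet{chan17} on partition matroids in the online model with free disposal. Offline, the optimal ratio is $1-1/e$ \citep{calinescu11}. For a single cardinality constraint, $1/2-\eps$ is attainable in one pass with near-linear space \citep{badanidiyuru14}.

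\paragraph{$k$-Submodular objectives}
\citet{ene22} gave a single-pass algorithm for individual budgets whose ratio tends to $0.2953$. Offline, greedy achieves $1/2$ under a common budget \citep{ohsaka15}. Without constraints, polynomially many queries cannot beat $k/(2k-1)$ \citep{chen26}.

\section{Preliminaries}

\paragraph{$k$-Submodular functions}
An \emph{allocation} is a tuple $\Xb=(X_1,\dots,X_k)$ of disjoint subsets of $V$. We write $\Xb\preceq\Yb$ if $X_a\subseteq Y_a$ for all $a$. We write $\Xb+\Yb$ for the partwise union of two allocations that use disjoint sets of items. For an item $e$ not used by $\Xb$, let $\Delta_{e,a}f(\Xb)$ be the gain from adding $e$ to $X_a$. The function $f$ is \emph{monotone} if all gains are non-negative. It is \emph{orthant submodular} if $\Delta_{e,a}f(\Xb)\ge\Delta_{e,a}f(\Yb)$ whenever $\Xb\preceq\Yb$ and $\Yb$ does not use $e$. A monotone function is $k$-submodular if and only if it is orthant submodular \citep{ward16}.

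\paragraph{Problem definition}
We are given a non-negative monotone $k$-submodular function $f$ and budgets $n_a\ge1$. An allocation $\Sb$ is feasible if $|S_a|\le n_a$ for all $a$, and $\OPT$ is the largest value of a feasible allocation. An algorithm has ratio $\alpha$ if, on every instance, its output is feasible and has expected value at least $\alpha\,\OPT$.

In submodular maximization with a partition matroid, each item $e$ belongs to one part $a(e)$, the function $f$ is a set function, and we may select $n_a$ items from part $a$. This is the special case with objective $\Xb\mapsto f(\{e:e\in X_{a(e)}\})$. Our lower bounds use weighted coverage functions. Each item is a subset of a weighted universe, and $f(S)$ is the weight of the union.

\paragraph{Space}
Our algorithm stores few items and queries $f$ only on stored items. Our lower bounds hold in two more permissive models. In both, an arriving item shows its part and the set it covers, and computation and randomness are free.
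\begin{itemize}
\item In the \emph{item model}, the algorithm may remember everything it has seen. It can hold only $s$ items, and it must output items that it holds. This includes online algorithms with free disposal and a buffer.
\item In the \emph{bit model}, the algorithm keeps $s$ bits between items and outputs positions in the stream. It need not have stored the items at these positions.
\end{itemize}
We say that an algorithm has \emph{space $s$} if it fits either model.

\paragraph{Outline}
Section \ref{sec:lower} gives the two hard instances and Section \ref{sec:alg} gives the algorithm, each with an overview of the analysis. Complete proofs are in Appendix \ref{sec:app}.

\section{Space Lower Bounds}\label{sec:lower}

\subsection{Round Systems and Reservoirs}

Both instances are built from two components. The first accounts for the limited space, and the second determines the objective.

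\paragraph{Round systems}
A \emph{round system} has a fixed finite universe of total weight $\Lambda$ and independent random variables $H_1,\dots,H_T$. For each round $t$, it has a finite set $E_t$ of \emph{candidates} that is determined by $H_1,\dots,H_{t-1}$. A candidate $e$ has a part $a(e)\in[k]$ and covers a subset of the universe. We specify three further objects, all of which may depend on $H_1,\dots,H_T$.
\begin{itemize}
\item Some candidates are declared \emph{lucky}. The system has \emph{luck} $\pi$ if, conditioned on any value of $H_1,\dots,H_{t-1}$, each $e\in E_t$ is lucky with probability at most $\pi$.
\item A \emph{planted solution} is a set $O$ of candidates with at most one in each part.
\item A \emph{certificate} consists of non-negative numbers $\Gamma,P_1,\dots,P_k$ such that every set $S$ of candidates that are not lucky satisfies $f(S)\le\Gamma+\sum_{e\in S}P_{a(e)}$.
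\end{itemize}
An algorithm with little space is unlikely to output a lucky candidate. This gives the following bound.

\begin{lem}\label{lem:round}
Consider a round system with luck $\pi$, and let $n,s,Q\ge1$ be integers such that $n|E_t|\le Q$ always holds. Suppose that a single-pass algorithm with space $s$ has ratio $\alpha$ on coverage instances with $k$ parts, all budgets equal to $n$, and at most $TQ^2$ items. Then
\[
\alpha\left(\E f(O)-TQe^{-Q}\Lambda\right)\le\E\Big[\Gamma+\sum_aP_a\Big]+2snkT\pi\Lambda .
\]
\end{lem}

\paragraph{Reservoirs}
A \emph{reservoir} is a portion of the universe in which weight is born and retired over $T$ rounds. It has levels $0<W_1\le\dots\le W_T$, a finite set $\mathcal J$ of \emph{slots}, a number $\delta>0$, and an integer $c\ge1$. Let $\lambda=c\delta$. Its points are the pairs $(t_0,\xi)$ with $t_0\in[T]$ and $\xi\in\{0,1\}^{[T]\times\mathcal J}$. The weight of a point is $\omega_{t_0}\Pr[\xi]$. Here the coordinates of $\xi$ are independent and equal to $1$ with probability $1-e^{-\delta}$, and
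\[
\omega_1=W_1,\qquad\omega_t=W_t-e^{-\lambda}W_{t-1}\quad(t\ge2).
\]
In each round $t$, a set $R_t$ of exactly $c$ slots is \emph{retired}. A point is \emph{active} in round $t$ if $t_0\le t$ and $\xi_{t',j}=0$ for all $t_0\le t'<t$ and $j\in R_{t'}$. The active points have total weight $\sum_{t_0\le t}\omega_{t_0}e^{-\lambda(t-t_0)}=W_t$.

The \emph{piece} $C(t,j)$ is the set of points that are active in round $t$ and have $\xi_{t,j}=1$. Its weight is at most $\delta W_t$, and it depends only on $R_1,\dots,R_{t-1}$. Pieces of retired slots never overlap with pieces of later rounds. All other pieces do, and this limits their total value. We write $z^+=\max\{z,0\}$.

\begin{lem}\label{lem:res}
Fix $R_1,\dots,R_T$.
\begin{enumerate}
\item If $R'_t\subseteq R_t$ for all $t$, then the pieces $C(t,j)$ with $j\in R'_t$ cover weight at least $(1-e^{-\lambda})\sum_tW_t|R'_t|/c$.
\item Let $\tau\in[T]$, and let $F$ be a set of pairs $(t,j)$ with $t\le\tau$ and $j\notin R_t$. For every $\mu\ge0$, the corresponding pieces cover weight at most
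\[
W_\tau+\mu\delta|F|+(e^\lambda-1)\sum_{t<\tau}\Big(\big(\sqrt{W_t}-\sqrt\mu\big)^+\Big)^2 .
\]
\end{enumerate}
\end{lem}

\subsection{Subexponential Space}\label{sec:subexp}

Let $M$ be a large integer constant, and set
\[
T=M^2,\quad D=M^4,\quad d=M^5,\quad\lambda=M^{-1/2},\quad\theta=\frac{M-1}{D},\quad b=\Big\lfloor\frac{k^{1/d}}{D}\Big\rfloor,\quad q=bD .
\]
We identify $q^d\le k$ of the parts with the points of the grid $[q]^d$. The remaining parts receive no candidates. Let $x[i\to v]$ be the point obtained from $x$ by setting coordinate $i$ to $v$. If $v\ne x_i$, we call it a \emph{neighbor} of $x$.

The variable $H_t$ consists of a uniform offset $h_t\in\mathbb Z_M$ and independent functions $g_{t,1},\dots,g_{t,d}\colon[q]\to\mathbb Z_M$. Each function is uniform among those that take every non-zero value exactly $b$ times. The set $B_{t,i}=\{v:g_{t,i}(v)\ne0\}$ of \emph{rare} values is thus a uniform subset of $[q]$ of size $\theta q$. Define
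\[
\ell_t(x)=h_t+\sum_{i=1}^dg_{t,i}(x_i)\pmod M .
\]
A point $x$ is \emph{alive} in round $t$ if $\ell_{t'}(x)\ne0$ for all $t'<t$. Let $\tau(x)\in[T]$ be the last round in which it is alive.

Every grid point $y$ has its own reservoir, with pieces $C_y(t,j)$ and parameters
\[
W_t=(1-1/M)^{1-t},\qquad c=db,\qquad\delta=\lambda/c .
\]
Its slots are the neighbors of $y$ together with $c$ dummy slots. Suppose that $y$ is alive in round $t$ and $\ell_t(y)\neq0$. We call $y[i\to v]$ a \emph{supplier} of $y$ in round $t$ if
\[
g_{t,i}(y_i)=\ell_t(y),\qquad g_{t',i}(y_i)=0\ \text{ for }t'<t,\qquad g_{t',i}(v)=0\ \text{ for }t'\le t .
\]
Otherwise, $y$ has no suppliers in round $t$. The reservoir retires $c$ suppliers, chosen by a fixed rule. If there are fewer than $c$, it retires all of them and fills up with dummy slots.

Round $t$ has one candidate $e(t,x,A)$ for every alive $x$ and every tuple $A=(A_1,\dots,A_d)$ of subsets of $[q]$ of size $\theta q$. This candidate belongs to part $x$. It covers the pieces
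\[
C_y(t,x)\qquad\text{for all }y=x[i\to v]\text{ with }v\in A_i\setminus\{x_i\}\text{ that are alive in round }t .
\]
The candidates of round $t$ depend only on $H_1,\dots,H_{t-1}$. The planted solution contains $e(t,x,(B_{t,i})_{i})$ for every $x$ and $t$ such that $x$ is alive in round $t$ and $\ell_t(x)=0$.

\paragraph{Intuition}
In each round, a $1/M$ fraction of the alive parts stop, and the levels $W_t$ grow at the matching rate. All rounds therefore contribute equally to the optimum. The planted items of the stopping parts use the rare values to reach the reservoirs of the parts that continue. Together, they collect nearly all of the retired weight. An item chosen before $H_t$ is known has few rare values. It covers almost only reservoirs $y$ with $\tau(y)=\tau(x)$, so the algorithm is confined to the reservoirs of each part's own cluster.

Informally, measure time in units of $M$ rounds. Suppose the algorithm spends its budget with density $\rho(z)$ on items that arrived at time $z$ before the stop. It then obtains the fraction $\int_0^\infty e^{-z}\frac{\rho(z)}{1+\rho(z)}\,dz$ of the optimum. Subject to $\int\rho=1$, this is at most about $0.3316$.

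\begin{thm}\label{thm:subexp}
There is a constant $c_1>0$ such that the following holds for all large $k$ and all $n\le2^{k^{c_1}}$. No randomized single-pass algorithm with space $2^{k^{c_1}}$ has ratio $0.332$ for maximizing a coverage function under a partition matroid with $k$ parts of budget $n$. The same holds for monotone $k$-submodular maximization with these budgets.
\end{thm}

For $n=1$, the proof also gives a space bound of $m^{\Omega(1)}$, where $m$ is the length of the stream. It thus rules out space $\mathrm{poly}(r)\cdot m^{o(1)}$.

\paragraph{Analysis}
We outline the proof and give the details in Section \ref{app:subexp}. The reservoir of a typical alive point has about $c$ suppliers. The first part of Lemma \ref{lem:res} then gives (Lemma \ref{lem:planted})
\begin{equation}\label{eq:planted}
\E f(O)\ge q^dT\lambda\left(1-O(M^{-1/2})\right).
\end{equation}
We call a candidate lucky if it contains at least six times the expected number of rare values, for the current round or for some later round. This has probability $2^{-\Omega(b)}$ (Lemma \ref{lem:luck}). Almost all pieces of the other candidates use a slot that is not retired, in a reservoir with the same stopping time. We apply the second part of Lemma \ref{lem:res} with $\mu=\kappa^2W_{\tau(y)}$ and $\kappa=3/7$. This yields a certificate with (Lemma \ref{lem:cert})
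\begin{equation}\label{eq:cert}
\E\Big[\Gamma+\sum_aP_a\Big]\le q^dT\lambda\left((1-2\kappa)^2+2\kappa^2\ln\frac1\kappa+O(M^{-1/2})\right).
\end{equation}
The constant in \eqref{eq:cert} is below $0.3317$, and Lemma \ref{lem:round} completes the argument.

\paragraph{Comparison to previous work}
Retiring a hidden portion of the universe in each round is the triangular construction of \citet{karp90}. It was used for coverage functions by \citet{kapralov13} and, in a weighted form, for streaming by \citet{feldman23}. Growing weights with a random stopping time appear in the buyback lower bound of \citet{ashwinkumar09}. Hiding a partition of a grid goes back to the matching lower bounds of \citet{goel12}. There, the hidden object is one direction from a small family, so polynomial space can prepare for all of them. Our partition is given by random functions on a large alphabet. Most pairs of neighbors stay on the same side of it, yet its boundary is highly unpredictable at every point. This is what moves the space bound from near-linear to $2^{k^{\Omega(1)}}$. \citet{hajiaghayi26} have a smaller constant than ours but a near-linear space bound, so neither result implies the other.

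\subsection{Exponential Space}\label{sec:exp}

For a linear exponent, we hide a uniformly random half of the parts. Let $M$ be a large integer constant and $T=M^2$. Let $N$ be the largest even integer with $(N+1)T\le k$. There are $N$ \emph{groups}. Group $i$ has $N$ \emph{early} reservoirs, which run in rounds $1,\dots,T$, and $N$ \emph{late} reservoirs, which run in rounds $T+1,\dots,2T$. Every reservoir has $W_t=1$, slots $[M]$, $c=1$ and $\lambda=\delta=1/M$. In each of its rounds, it retires an independent uniform slot. These slots form the variables $H_t$. In addition, $H_T$ contains a uniform set $B\subseteq[N]$ of size $N/2$.

The parts are the pairs $(i,t)$ with $0\le i\le N$ and $t\in[T]$. A candidate \emph{on} a set of reservoirs chooses one slot in each of them and covers the corresponding pieces of the current round. All choices of slots are present. For each $t\in[T]$:
\begin{itemize}
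\item In round $t$, part $(i,t)$ with $i\ge1$ has the candidates on the early reservoirs of group $i$.
\item In round $t$, part $(0,t)$ has, for every $A\subseteq[N]$ of size $N/2$, the candidates on the early reservoirs of all groups in $A$.
\item In round $T+t$, part $(i,t)$ with $i\in B$ has the candidates on the late reservoirs of group $i$.
\end{itemize}
The planted solution always chooses the retired slots. It uses the early candidate for $i\notin B$, the late candidate for $i\in B$, and $A=B$ for the parts $(0,t)$. An algorithm does not know $B$ in time. Half of what it covers through the parts $(0,t)$ then falls on groups whose own parts already cover them. In Section \ref{app:exp}, we show that this limits the ratio to $17/35+o(1)$.

\begin{thm}\label{thm:exp}
There is a constant $c_2>0$ such that the following holds for all large $k$ and all $n\le2^{c_2k}$. No randomized single-pass algorithm with space $2^{c_2k}$ has ratio $0.486$ for either problem of Theorem \ref{thm:subexp}.
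\end{thm}

\section{An Algorithm with the Optimal Ratio}\label{sec:alg}

\begin{algorithm}
\textbf{Parameters}: guess $\gamma$ and a plan $(\beta^1,\dots,\beta^{j_0})$ with $j_0\le J$

\textbf{Input}: monotone $k$-submodular function $f$, budgets $\{n_a\}_{a\in[k]}$

$\Sb\gets(\emptyset,\dots,\emptyset)$

\textbf{for} phase $j=1,\dots,j_0$:

\quad\textbf{repeat}

\qquad read the next item $e$, and leave both loops if there is none

\qquad let $a=\arg\max_{a\in[k]}\{\Delta_{e,a}f(\Sb)-\beta^j_a\}$ and $w_e=\Delta_{e,a}f(\Sb)$

\qquad\textbf{if} $w_e\ge\beta^j_a$: add $e$ to $S_a$, and abandon the run if $|S_a|>2n_a$

\quad\textbf{until} in this phase, some part $a$ has received $b_a$ items or $f(\Sb)$ has grown by at least $\zeta$

for each $a$, keep only the $n_a$ items of $S_a$ with the largest weights $w_e$

\textbf{return} $\Sb$
\caption{\label{alg:run}One run for monotone $k$-submodular maximization.}
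\end{algorithm}

We may assume that the empty allocation has value $0$. Fix $\eps\in(0,1/2]$ and a guess $\gamma$ for $\OPT$. Set
\[
\phi=\frac{\eps^3}{8k},\qquad N=\frac{2k}{\phi},\qquad\zeta=\frac{\eps\gamma}{N},\qquad L=\Big\lceil\frac{2N}{\eps}\Big\rceil,\qquad J=\Big\lceil\frac{6N}{\eps}\Big\rceil .
\]
Part $a$ is \emph{large} if $n_a\ge1/\phi$, and \emph{small} otherwise. Its batch size $b_a$ and price unit $u_a$ are
\[
b_a=\lfloor\phi n_a\rfloor,\quad u_a=\eta_ab_a,\quad\text{where }\eta_a=\frac{32\gamma}{(\eps n_a)^2},
\]
if it is large, and $b_a=1$, $u_a=\zeta$ if it is small. A \emph{plan} is a sequence of at most $J$ price vectors $\beta$ with $\beta_a\in\{0,u_a,\dots,Lu_a,\infty\}$. Algorithm \ref{alg:run} executes one plan.

The full algorithm tracks the largest value $v_{\max}$ of a single item in a single part, over the items seen so far including the current one. For every power of two $\gamma$ with $v_{\max}/2<\gamma\le rv_{\max}/\eps$, it executes all plans in parallel. These runs start when $\gamma$ enters the range and are dropped when it leaves. The output is the best allocation that any remaining run returns.

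\paragraph{Intuition}
Suppose we knew when the items of the optimum arrive. We could raise the price of a part whenever we allocate to it, and lower it whenever an optimal item for it passes. This would keep each part close to its budget, and the prices paid on our items would cancel those charged for the optimal items. A short plan cannot name these arrival times. We therefore show that each price decrease can be moved back to the end of a phase, at a small cost.

\begin{thm}\label{thm:alg}
For arbitrary budgets, the algorithm is deterministic, makes one pass and has ratio $1/2-15\eps$. It maintains $\log(r/\eps)\cdot2^{O(k^3\eps^{-4}\log(k/\eps))}$ runs. Each run stores $O(r)$ items and makes $O(k)$ queries per item. If all budgets are $1$, then $(k/\eps)^{O(k)}$ runs suffice.
\end{thm}

\paragraph{Analysis}
We construct a good plan by trial and error, using knowledge of the optimum. We simulate a phase with the current prices. If few optimal items pass during the phase, we add it to the plan. Otherwise, we reject it. A rejected phase gains less than $\zeta$ before its last item. It thus proves that the optimal items it has passed are worth little more than their prices, relative to the \emph{current} allocation. We charge these items immediately, lower the prices and try again. There are at most $N$ rejections, so their total cost is $O(\eps\gamma)$. The details are in Section \ref{app:alg}.

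\paragraph{Comparison to previous work}
The rule for allocating an item is that of \citet{feldman09}, \citet{ene22} and \citet{spaeh23}, who compute the prices from past items. We enumerate price schedules instead, and we do not dispose of items during the pass. We compare with the optimum through the hybrid argument of \citet{ward16} and \citet{ohsaka15}, and we guess $\OPT$ as in \citet{badanidiyuru14}. \citet{huang22} branch on a threshold for each selected item, and we treat small parts in the same way. Doing so for all parts would take space exponential in $r$. Batches and rejected phases remove the budgets from the exponent.

\section*{Conclusion}

For every fixed ratio in $[0.332,1/2)$, single-pass monotone $k$-submodular maximization with individual budgets is possible with space $\widetilde O(r)\cdot2^{k^{O(1)}}$, and it needs space $2^{k^{\Omega(1)}}$. The lower bounds already hold for partition matroids. \textbf{Limitations:} We do not determine the exact ratio for polynomial space, and the interval from $0.3178$ to $0.332$ remains open. The constants $c_1$ and $c_2$ are very small. Our algorithm keeps many solutions, so it is not online, and its dependence on $k$ and $\eps$ is not practical.

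\newpage
\appendix
\section{Omitted Analyses}\label{sec:app}

\subsection{Tail Bounds}

Suppose we have $K$ events, any $j$ of which hold simultaneously with probability at most $\theta^j$. A union bound with $j=\lceil6\theta K\rceil$ gives
\begin{equation}\label{eq:tail}
\Pr[\text{at least }6\theta K\text{ of the events hold}]\le\binom Kj\theta^j\le\Big(\frac{e\theta K}{j}\Big)^j\le2^{-6\theta K}.
\end{equation}
We also use the following inequality of \citet{hoeffding63}. If $X$ is the number of marked elements among $j$ elements drawn uniformly without replacement, then $\Pr[X\ge\E X+z]\le\exp(-2z^2/j)$ for all $z\ge0$.

\subsection{Round Systems}

\begin{proof}[Proof (Lemma \ref{lem:round})]
Take $n$ disjoint copies of the universe, with one copy of every candidate in each. The copies share the parts and the variables $H_t$, and a copy is lucky if the original is. In round $t$, the stream consists of $Q^2$ independent uniform samples from the copies of $E_t$. The round is empty if $E_t$ is. Repeated samples are distinct items that cover the same set.

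All copies of all candidates appear, except with probability at most $TQ(1-1/Q)^{Q^2}\le TQe^{-Q}$. If they do, the $n$ copies of $O$ form a feasible solution. Since $f(O)\le\Lambda$,
\[
\E[\OPT]\ge n\left(\E f(O)-TQe^{-Q}\Lambda\right).
\]
If the output contains no lucky item, we apply the certificate in each copy. The output has at most $n$ items per part, so its value is at most $n(\Gamma+\sum_aP_a)$. Its value is always at most $n\Lambda$. Let $r=nk$. It remains to show that, for each $t$, the output contains a lucky item of round $t$ with probability at most $2sr\pi$.

Condition on the random bits of the algorithm, on $H_1,\dots,H_{t-1}$, and on the samples of earlier rounds. Let $Y$ be the sequence of samples of round $t$. Let $Z$ consist of $H_t,\dots,H_T$ and all later samples. Then $Y$ and $Z$ are independent, and each fixed candidate of round $t$ is lucky under $Z$ with probability at most $\pi$.

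In the item model, any output item of round $t$ is among the at most $s$ items held at the end of that round. These are determined by $Y$. The probability is therefore at most $s\pi$.

For the bit model, we use the standard multi-instance argument for removing advice (see, e.g., \citealp{chung20}). Let $\sigma(Y)\in\{0,1\}^s$ be the memory after round $t$. For any $\sigma\in\{0,1\}^s$, let $\mathrm{out}(\sigma,Z)$ be the set of positions of round $t$ that are output from memory $\sigma$ on the future $Z$. We take this set to be empty if it has more than $r$ elements. Say that $(\sigma,Z)$ \emph{hits} $Y$ if one of these positions holds a sample that is lucky under $Z$. Let $p_0$ be the probability that $(\sigma(Y),Z)$ hits $Y$. Draw independent copies $Z_1,\dots,Z_s$ of $Z$. By Jensen's inequality, all pairs $(\sigma(Y),Z_i)$ hit $Y$ with probability at least $p_0^s$.

Now fix $\sigma$. For $i=1,\dots,s$, reveal $Z_i$ and then the entries of $Y$ at $\mathrm{out}(\sigma,Z_i)$. Before step $i$, at most $(i-1)r$ entries are known, and each is lucky under $Z_i$ with probability at most $\pi$. At most $r$ new entries are revealed in step $i$. Given $Z_i$, they are fresh uniform samples, so the probability that one of them is lucky is at most $r\pi$. Conditioned on the earlier steps, step $i$ is thus a hit with probability at most $ir\pi\le sr\pi$. A union bound over $\sigma$ gives $p_0^s\le2^s(sr\pi)^s$, and so $p_0\le2sr\pi$.
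\end{proof}

\subsection{Reservoirs}

\begin{proof}[Proof (Lemma \ref{lem:res})]
Let $p=1-e^{-\lambda}$. We use throughout that the coordinates $\xi_{t,j}$ of round $t$ are independent of each other, of $t_0$, and of all earlier coordinates.

For the first part, the chosen pieces of round $t$ cover weight $W_t(1-e^{-\delta|R'_t|})$. By concavity, this is at least $pW_t|R'_t|/c$. Their points are not active in any later round, so different rounds cover disjoint sets.

For the second part, let $z_t$ be $\delta$ times the number of pairs of $F$ in round $t$. Let $u_tW_t$ be the weight of the points that are active in round $t$ and are not covered by the pieces of $F$ from earlier rounds. Then $u_1=1$. After the pieces of round $t$, the active uncovered weight is $v_tW_t$, where $v_t=e^{-z_t}u_t\in(0,1]$.

Since $F$ uses no retired slot, round $t$ retires a fraction $p$ of the covered active weight $(1-v_t)W_t$. Newly born points are uncovered. Hence
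\[
(1-u_{t+1})W_{t+1}=(1-p)(1-v_t)W_t .
\]
Define $y_t\in(0,1]$ by $1-y_t=(1-p)(1-v_t)$. Since $W_{t+1}\ge W_t$, we have $u_{t+1}\ge y_t$.

A covered point is either active in round $\tau$, or it was retired in some round $t<\tau$ at a time when it was already covered. So the covered weight is at most
\[
W_\tau+p\sum_{t<\tau}W_t(1-v_t)=W_\tau+\frac p{1-p}\sum_{t<\tau}W_t(1-y_t).
\]
On the other hand, $u_1\ge v_\tau$ and $y_t-v_t=p(1-v_t)$, so
\[
\delta|F|=\sum_{t\le\tau}\ln\frac{u_t}{v_t}\ge\sum_{t<\tau}\ln\frac{u_{t+1}}{v_t}\ge\sum_{t<\tau}\Big(1-\frac{v_t}{y_t}\Big)=\frac p{1-p}\sum_{t<\tau}\frac{1-y_t}{y_t}.
\]
Subtract $\mu$ times this inequality from the previous bound, and note that $p/(1-p)=e^\lambda-1$. It remains to check that, for $y\in(0,1]$,
\[
(1-y)\Big(W-\frac\mu y\Big)\le\Big(\big(\sqrt W-\sqrt\mu\big)^+\Big)^2 .
\]
The left side is non-positive if $\mu\ge W$. In general it equals $W+\mu-(Wy+\mu/y)$, which is at most $W+\mu-2\sqrt{W\mu}$.
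\end{proof}

\subsection{Subexponential Space}\label{app:subexp}

\subsubsection{Analysis}

Fix a grid point $x$. Because of the offsets $h_t$, the vector $(\ell_t(x))_{t\in[T]}$ is uniform in $\mathbb Z_M^T$ and independent of all functions $g_{t,i}$. In particular, $x$ is alive in round $t$ with probability $1/W_t$, and
\begin{equation}\label{eq:wtau}
\E W_{\tau(x)}=\frac{T-1}{M}+1\le M+1 .
\end{equation}
Each candidate has at most $K=d\theta q$ pieces. Our parameters satisfy
\[
\delta K=\lambda(M-1),\qquad T\theta\le1/M,\qquad\theta K=M(M-1)^2b\ge2b .
\]

\begin{lem}\label{lem:planted}
We have
\[
\E f(O)\ge q^dT(1-e^{-\lambda})\Big(1-\frac1M\Big)(1-T\theta)\Big(1-T\theta-\sqrt{D/d}\Big).
\]
\end{lem}

\begin{proof}
Let $x=y[i\to v]$ be a supplier of $y$ in round $t$. Then $\ell_{t'}(x)=\ell_{t'}(y)\ne0$ for $t'<t$, and $\ell_t(x)=\ell_t(y)-g_{t,i}(y_i)=0$. So the planted item of part $x$ belongs to round $t$. It covers $C_y(t,x)$, because $y=x[i\to y_i]$ is alive and $y_i\in B_{t,i}$. Thus $O$ covers the pieces of all retired slots that are not dummies.

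Fix $y$ and $t$. With probability $(1-1/M)/W_t$, the point $y$ is alive in round $t$ and $\ell_t(y)\ne0$. Condition on any values of $\ell_1(y),\dots,\ell_t(y)$ with this property. This does not change the distribution of the functions $g$. Let $Z$ be the number of coordinates $i$ with $g_{t,i}(y_i)=\ell_t(y)$ and $g_{t',i}(y_i)=0$ for all $t'<t$. It is binomial, with mean between $(1-T\theta)d/D$ and $d/D$.

Each such coordinate gives at least $(1-T\theta)q$ suppliers. Since $c=qd/D$, the fraction of retired slots that are not dummies is at least $(1-T\theta)\min\{1,ZD/d\}$. Moreover,
\[
\E\min\{1,ZD/d\}\ge\frac Dd\big(\E Z-\E|Z-\E Z|\big)\ge1-T\theta-\sqrt{D/d}.
\]
The claim follows from the first part of Lemma \ref{lem:res}, summed over $y$.
\end{proof}

We declare $e(t,x,A)$ lucky if $\sum_i|A_i\cap B_{t',i}|\ge6\theta K$ for some $t'\ge t$.

\begin{lem}\label{lem:luck}
The system has luck $\pi=T2^{-12b}$.
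\end{lem}

\begin{proof}
For $t'\ge t$, the sets $B_{t',i}$ are independent uniform subsets of $[q]$ of size $\theta q$, and they are independent of $H_1,\dots,H_{t-1}$. So any $j$ of the $K$ events $\{v\in B_{t',i}\}$ with $v\in A_i$ hold simultaneously with probability at most $\theta^j$. We apply \eqref{eq:tail} and take a union bound over $t'$.
\end{proof}

\begin{lem}\label{lem:cert}
Let $\kappa\in(0,1)$ and $I=1-4\kappa+3\kappa^2+2\kappa^2\ln(1/\kappa)$. There is a certificate with
\[
\E\Big[\Gamma+\sum_aP_a\Big]\le q^d(M+1)\Big(1+(e^\lambda-1)MI+\lambda M(\kappa^2+7T\theta)\Big).
\]
\end{lem}

\begin{proof}
Let $S$ be a set of candidates that are not lucky. Consider $e(t,x,A)\in S$ and one of its pieces $C_y(t,x)$, where $y=x[i\to v]$. Call the piece \emph{clean} if $g_{t',i}(x_i)=g_{t',i}(v)=0$ for all $t'\ge t$. In that case, both $x$ and $y$ are alive in round $t$ and $\ell_{t'}(x)=\ell_{t'}(y)$ for all $t'\ge t$. So $t\le\tau(y)=\tau(x)$. Also $g_{t,i}(y_i)=0$, so $x$ is not a supplier of $y$ in round $t$, and its slot is not retired.

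We first bound the pieces that are not clean. Let $\nu(x)$ be the number of coordinates $i$ such that $x_i\in B_{t',i}$ for some $t'\in[T]$. The candidate is not lucky, so at most $6T\theta K+\theta q\,\nu(x)$ of its pieces are not clean. Each of them has weight at most $\delta W_t\le\delta W_{\tau(x)}$.

Next, we apply the second part of Lemma \ref{lem:res} to the clean pieces in the reservoir of $y$, with $\tau=\tau(y)$ and $\mu=\kappa^2W_\tau$. Since $W_{\tau-j}\le e^{-j/M}W_\tau$, we have
\[
\sum_{t<\tau}\Big(\big(\sqrt{W_t}-\sqrt\mu\big)^+\Big)^2\le MW_\tau\int_0^\infty\Big(\big(e^{-z/2}-\kappa\big)^+\Big)^2dz=2MW_\tau\int_\kappa^1\frac{(u-\kappa)^2}{u}\,du=MIW_\tau .
\]
We charge the term $\mu\delta|F|$ to the candidates. A clean piece of a candidate in part $x$ is charged $\delta\kappa^2W_{\tau(y)}=\delta\kappa^2W_{\tau(x)}$. Altogether, $f(S)\le\Gamma+\sum_{e\in S}P_{a(e)}$ for
\[
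\Gamma=\sum_yW_{\tau(y)}\big(1+(e^\lambda-1)MI\big),\qquad P_x=\delta W_{\tau(x)}\big(\kappa^2K+6T\theta K+\theta q\,\nu(x)\big).
\]
Parts outside the grid have $P_a=0$. The variable $\nu(x)$ is independent of $\tau(x)$, and $\theta q\,\E\nu(x)\le T\theta K$. The claim follows from \eqref{eq:wtau} and $\delta K\le\lambda M$.
\end{proof}

\subsubsection{Setting the Parameters}

\begin{proof}[Proof (Theorem \ref{thm:subexp})]
With $T=M^2$, $\lambda=M^{-1/2}$ and $D/d=1/M$, Lemmas \ref{lem:planted} and \ref{lem:cert} give \eqref{eq:planted} and \eqref{eq:cert}. The hidden constants do not depend on $k$. For $\kappa=3/7$,
\[
I+\kappa^2=(1-2\kappa)^2+2\kappa^2\ln\frac1\kappa=\frac{1+18\ln(7/3)}{49}<0.3317 .
\]
Fix $M$ so large that $\E[\Gamma+\sum_aP_a]\le0.3318\,\E f(O)$. The universe has weight $\Lambda\le q^dTW_T$, so $\Lambda/\E f(O)$ is bounded by a constant that depends only on $M$.

Suppose that $s,n\le2^b$, and apply Lemma \ref{lem:round} with $Q=nk2^{dq}$. As $k\to\infty$, we have $TQe^{-Q}\to0$. By Lemma \ref{lem:luck}, we also have $2snkT\pi\le2T^2k\,2^{-10b}\to0$. Hence $\alpha<0.332$ for all large $k$. Finally, $b\ge k^{c_1}$ for $c_1=1/(2d)$ and large $k$.

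For $n=1$, the stream has length at most $TQ^2=2^{O(b)}$. The space bound $2^b$ is therefore also $m^{\Omega(1)}$.
\end{proof}

\subsection{Exponential Space}\label{app:exp}

\subsubsection{Analysis}

The system has $2T$ rounds. Since $B$ is part of $H_T$, the candidates of each round depend only on earlier variables. The planted solution covers every retired piece in all $N^2$ early reservoirs and in the $N^2/2$ late reservoirs of the groups in $B$. By the first part of Lemma \ref{lem:res},
\begin{equation}\label{eq:planted2}
f(O)\ge\tfrac32N^2T(1-e^{-\lambda}).
\end{equation}

A candidate has $K\in\{N,N^2/2\}$ pieces. We declare it lucky if at least $6K/M$ of its slots are retired in its round. We also declare a candidate of part $(0,t)$ lucky if $|A\cap B|\ge N/4+N/M$. By \eqref{eq:tail}, the first event has probability at most $2^{-6N/M}$. By Hoeffding's inequality, the second has probability at most $\exp(-4N/M^2)$. So the system has luck $\pi=2\cdot2^{-N/M^2}$.

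\begin{lem}\label{lem:cert2}
There is a certificate with $\Gamma+\sum_aP_a\le\lambda TN^2\left(\frac{51}{70}+O(1/M)\right)$.
\end{lem}

\begin{proof}
Let $\mu_0=(2/5)^2$ and $\mu_1=(4/7)^2$. We apply the second part of Lemma \ref{lem:res} to the pieces whose slots are not retired. We use $\mu_0$ for the $N^2/2$ early reservoirs of the groups outside $B$. We use $\mu_1$ for the $N^2$ early and late reservoirs of the groups in $B$. No candidate touches the other reservoirs. The terms that do not depend on the chosen pieces sum to at most
\[
\Gamma=\tfrac32N^2+(e^\lambda-1)TN^2\Big(\frac12\cdot\frac9{25}+\frac9{49}\Big).
\]
A piece whose slot is not retired is charged $\delta\mu_0$ or $\delta\mu_1$. A piece whose slot is retired is charged $\delta$, which bounds its weight. For candidates that are not lucky, the total charge is at most
\[
P_{(i,t)}=\begin{cases}
\delta N(\mu_0+6/M)&\text{if }i\in[N]\setminus B,\\
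\delta N(\mu_1+6/M)&\text{if }i\in B,\\
\delta N^2\big((\mu_0+\mu_1)/4+4/M\big)&\text{if }i=0.
\end{cases}
\]
In the last case, we used $|A|=N/2$, $|A\cap B|<N/4+N/M$ and $\mu_0<\mu_1<1$. Since $\delta=\lambda=1/M$ and $\lambda T=M$, the sum is
\[
\lambda TN^2\Big(\frac9{50}+\frac9{49}+\frac34\Big(\frac4{25}+\frac{16}{49}\Big)+O(1/M)\Big)=\lambda TN^2\Big(\frac{51}{70}+O(1/M)\Big).\qedhere
\]
\end{proof}

\subsubsection{Setting the Parameters}

\begin{proof}[Proof (Theorem \ref{thm:exp})]
By \eqref{eq:planted2} and Lemma \ref{lem:cert2}, the certificate is at most a fraction $17/35+O(1/M)$ of $f(O)$. Since $17/35<0.4858$, we can fix $M$ so that this fraction is at most $0.4859$. We have $\Lambda\le2N^2T$, so $\Lambda/f(O)$ is bounded by a constant.

Let $c_2=1/(4M^4)$. Since $N\ge k/M^2-3$, we have $\pi=O(2^{-k/M^4})$. So $snk\pi\to0$ for $s,n\le2^{c_2k}$. Lemma \ref{lem:round}, with $2T$ rounds and a large enough $Q$, gives $\alpha<0.486$ for all large $k$.
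\end{proof}

\subsection{The Algorithm}\label{app:alg}

\subsubsection{Analysis}

Assume that $\OPT>0$, and let $\gamma$ be the power of two with $\OPT/2<\gamma\le\OPT$. We always have $v_{\max}\le\OPT$, and at the end of the stream $\OPT\le rv_{\max}$. So the runs for $\gamma$ are started and are never dropped. Every item before their start has value less than $\eps\gamma/r$ in every part. Let $\Ob$ be an optimal allocation with these items removed. By orthant submodularity,
\begin{equation}\label{eq:start}
f(\Ob)\ge\OPT-\eps\gamma .
\end{equation}
We write $a^*(o)$ for the part of an item $o$ in $\Ob$, and $a(e)$ for the part to which a phase allocates an item $e$.

\begin{lem}\label{lem:hybrid}
Suppose that a phase with prices $\beta$ starts from the allocation $\Sb$. Let $\mathcal I$ be an initial segment of the items that it reads, and let $\Xb$ be the allocation that it adds on $\mathcal I$. Let $\Cb\preceq\Ob$ use only items of $\mathcal I$, and let $\Rb$ be an allocation of items that arrive after $\mathcal I$. Then
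\[
f(\Sb+\Cb+\Rb)-f(\Sb+\Xb+\Rb)\le\sum_{o\in\Cb}\beta_{a^*(o)}+\sum_{e\in\Xb}\big(w_e-\beta_{a(e)}\big).
\]
\end{lem}

\begin{proof}
Go through $\mathcal I$ in order, and change the status of each item from its status in $\Cb$ to its status in $\Xb$. Adding an item does not decrease the value. When we remove $o\in\Cb$, the rest of the current allocation contains $\Sb+\Xb_{<o}$, where $\Xb_{<o}$ is the portion of $\Xb$ that arrived before $o$. So the loss is at most $\Delta_{o,a^*(o)}f(\Sb+\Xb_{<o})$. By the allocation rule, this is at most $\beta_{a^*(o)}$ if $o\notin\Xb$, and at most $\beta_{a^*(o)}+w_o-\beta_{a(o)}$ if $o\in\Xb$. Finally, $w_e\ge\beta_{a(e)}$ for all $e\in\Xb$.
\end{proof}

We now construct a plan, together with the allocation $\Sb$ that it produces. Each item of $\Ob$ is \emph{pending} at first and is later \emph{settled}. All pending items will lie after the current position in the stream. For a large part $a$, let $x_a$ be $|S_a|$ minus the number of settled items of $O_a$.

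While some item is pending, we simulate one phase from the current position and allocation, with prices
\[
\beta_a=u_a\lfloor x_a^+/b_a\rfloor\ \text{ for large parts},\qquad\beta_a=\infty\ \text{ for small parts}.
\]
Consider the pending items that this trial reads. We call such an item \emph{excessive} if it belongs to a small part in $\Ob$, or if it is the $(b_a+1)$-th of them that belongs to a large part $a$.
\begin{enumerate}
\item If no item is excessive, we \emph{accept} the trial. We append $\beta$ to the plan, update $\Sb$ and the position, and settle the pending items that were read.
\item Otherwise, let $o^*$ be the first excessive item. We \emph{reject} the trial and leave the plan, $\Sb$ and the position unchanged. We settle all pending items that arrive strictly before $o^*$.
\item If we rejected and $a=a^*(o^*)$ is small, we also append a \emph{special} phase. Its prices are $\beta_a=\zeta\lfloor\Delta_{o^*,a}f(\Sb)/\zeta\rfloor$ and $\infty$ for all other parts. Since $b_a=1$ and $o^*$ meets the price, this phase allocates exactly one item and ends no later than $o^*$. We update $\Sb$ and the position, and we settle $o^*$.
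\end{enumerate}
Each trial advances the position or settles an item, so the construction terminates. A rejection either settles $b_a$ items of a large part or is followed by a special phase. A large part has $n_a/b_a\le2/\phi$, and a small part has $n_a<1/\phi$. So there are at most $N=2k/\phi$ rejections, and at most $N$ special phases.

\begin{lem}\label{lem:budget}
At all times, $|S_a|\le(1+\eps)n_a$ for all parts, and $f(\Sb)<4\gamma$.
\end{lem}

\begin{proof}
A small part receives one item for each of its settled items, so it stays within its budget. Any allocation with at most $2n_a$ items in each part is the union of two feasible ones. Its value is therefore at most $2\,\OPT<4\gamma$.

Consider the first moment at which a large part $a$ has more than $(1+\eps)n_a$ items. It then has at most $2n_a$ items, so $f(\Sb)<4\gamma$. At least $\eps n_a/2$ of its items raised $|S_a|$ to a value above $(1+\eps/2)n_a$. At the start of the phase of any such item, we had $x_a\ge|S_a|-n_a\ge\eps n_a/2-b_a$. Since $b_a\le\eps n_a/8$, its price was at least
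\[
\eta_a(x_a-b_a)\ge\eta_a(\eps n_a/2-2b_a)\ge\eta_a\eps n_a/4 .
\]
The value $f(\Sb)$ is the sum of the weights $w_e$, which are non-negative and at least the prices. So $f(\Sb)\ge\eta_a\eps^2n_a^2/8=4\gamma$, a contradiction.
\end{proof}

For a large part $a$, let $\Pi_a$ be the sum of the prices of the items of $O_a$, each taken from the trial that settled it. Let $\Pi'_a$ be the sum of the prices of the items of $S_a$, each taken from the phase that allocated it.

\begin{lem}\label{lem:prices}
For every large part $a$, we have $\Pi_a-\Pi'_a\le24\eps\gamma/k$.
\end{lem}

\begin{proof}
Let $\Phi(x)=\eta_a(x^+)^2/2$. Consider a trial that adds $i$ items to $S_a$ and settles $j$ items of $O_a$, where $i=0$ if it is rejected. We have $i,j\le b_a$ and $0\le\eta_ax_a^+-\beta_a\le\eta_ab_a$. The derivative of $\Phi$ is $\eta_a$-Lipschitz, so
\[
\Phi(x_a+i-j)-\Phi(x_a)\le\eta_ax_a^+(i-j)+\frac{\eta_a}2(i-j)^2\le\beta_a(i-j)+2\eta_ab_a(i+j).
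\]
Special phases do not change $x_a$. We sum over all trials and use $\Phi(0)=0$ and $\Phi\ge0$. With Lemma \ref{lem:budget}, this gives
\[
\Pi_a-\Pi'_a\le2\eta_ab_a(|S_a|+n_a)\le6\eta_a\phi n_a^2=24\eps\gamma/k .\qedhere
\]
\end{proof}

\begin{lem}\label{lem:value}
The final allocation satisfies $f(\Ob)\le2f(\Sb)+27\eps\gamma$.
\end{lem}

\begin{proof}
Consider the hybrid that consists of $\Sb$ and the pending portion of $\Ob$. It is an allocation, because the pending items lie after the current position. It equals $\Ob$ at the start and $\Sb$ at the end. We bound the decrease of its value in each step. Let $\Cb$ be the items that the step settles, and let $\Rb$ be the items that remain pending.

For an accepted trial, Lemma \ref{lem:hybrid} bounds the decrease by $\sum_{o\in\Cb}\beta_{a^*(o)}+\sum_{e\in\Xb}(w_e-\beta_{a(e)})$.

For a rejected trial, let $\Xb$ be what the trial allocated strictly before $o^*$. The trial went on to read $o^*$, so $\sum_{e\in\Xb}w_e=f(\Sb+\Xb)-f(\Sb)<\zeta$. We use orthant submodularity, and then Lemma \ref{lem:hybrid} with an empty allocation in place of $\Rb$. This gives
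\[
f(\Sb+\Cb+\Rb)-f(\Sb+\Rb)\le f(\Sb+\Cb)-f(\Sb)\le f(\Sb+\Cb)-f(\Sb+\Xb)+\zeta\le\sum_{o\in\Cb}\beta_{a^*(o)}+2\zeta .
\]

For a special phase, $o^*$ is the earliest pending item. Removing it from the hybrid loses at most $\Delta_{o^*,a}f(\Sb)<\beta_a+\zeta\le w_e+\zeta$, where $e$ is the allocated item. The item $e$ arrives no later than $o^*$, so it is not in the hybrid at this point. Adding it loses nothing.

We sum these bounds, and use $\sum_{e\in\Sb}w_e=f(\Sb)$ and Lemma \ref{lem:prices}:
\[
f(\Ob)-f(\Sb)\le f(\Sb)+\sum_{a\text{ large}}(\Pi_a-\Pi'_a)+3N\zeta\le f(\Sb)+27\eps\gamma .\qedhere
\]
\end{proof}

\subsubsection{Setting the Parameters}

\begin{proof}[Proof (Theorem \ref{thm:alg})]
We first check that the algorithm enumerates the plan we constructed. By Lemma \ref{lem:budget}, its run is not abandoned, and $x_a/b_a\le2n_a/b_a\le4/\phi\le L$ for large parts. The finite price of a special phase is at most $\OPT<2\gamma\le L\zeta$. So all prices lie in the allowed sets.

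At most $4k/\phi=2N$ phases end because a part has received a full batch. At most $4\gamma/\zeta=4N/\eps$ phases end because of their gain, and at most one ends because the stream does. The plan thus has at most $J$ phases.

Let $\Sb'$ be the allocation that this run returns. By orthant submodularity, $f(\Sb')\ge\sum_{e\in\Sb'}w_e$. By Lemma \ref{lem:budget}, this sum is at least $f(\Sb)/(1+\eps)$. Lemma \ref{lem:value} and \eqref{eq:start} now give
\[
f(\Sb')\ge\frac{\OPT-28\eps\gamma}{2(1+\eps)}\ge\Big(\frac12-15\eps\Big)\OPT .
\]

There are $O(\log(r/\eps))$ guesses at any time. Since $J,L=O(k^2/\eps^4)$, each guess has at most $(J+1)(L+2)^{kJ}=2^{O(k^3\eps^{-4}\log(k/\eps))}$ plans. A run stores $O(r)$ items with their weights, and it computes $k$ gains per item.

If all budgets are $1$, then all parts are small and every trial is rejected. The constructed plan then consists of at most $k$ special phases, each described by one part and one price. It suffices to enumerate these $(k/\eps)^{O(k)}$ plans.
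\end{proof}

\end{document}
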